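\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\bk{\mathbf{k}}
\def\Aut{\mathsf{Aut}}
\def\Bim{\mathsf{Bim}}
\def\GL{\mathsf{GL}}
\def\SL{\mathsf{SL}}
\def\PGL{\mathsf{PGL}}
\def\End{\mathsf{End}}
\def\Div{\mathsf{Div}_\infty}
\def\vol{\mathsf{vol}}
\def\dist{\mathsf{dist}}
\def\fa{\mathfrak{a}}
\def\fn{\mathfrak{n}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}

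\begin{document}

\title[Bimeromorphic actions on K\"ahler threefolds]
{Bimeromorphic actions of higher rank lattices in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a lattice in a simple Lie group of real rank at least $2$ act bimeromorphically on a compact K\"ahler threefold, with an element of dynamical degree larger than $1$. We prove that the lattice is commensurable to $\SL_3(\Z)$ or to $\SL_3$ of an imaginary quadratic ring. The action is virtually conjugate to a Kummer example, except that $\SL_3(\Z)$ may instead act on a quasi-affine model. This extends the theorem of Cantat and Zeghib from automorphisms to bimeromorphic transformations. In particular, no cocompact lattice has such an action.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Zimmer's program and bimeromorphic transformations}

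Throughout, $G$ is a connected real Lie group with finite center, simple Lie algebra, and real rank at least $2$, and $\Gamma$ is a lattice in $G$. Zimmer's program asks for a description of the actions of $\Gamma$ in low dimension. For automorphisms of compact K\"ahler threefolds, the answer is due to Cantat and Zeghib. A property holds {\bf virtually} if it holds for a subgroup of finite index, and $\cO_d$ denotes the ring of integers of an imaginary quadratic field.

\begin{thm}[\cite{CZ1}, see also \cite{CZ2}]\label{thm:CZ}
Let $M$ be a connected compact K\"ahler threefold and $\Gamma\to\Aut(M)$ a morphism whose image is not virtually contained in $\Aut(M)^0$. Then $\Gamma$ is commensurable to $\SL_3(\Z)$ or $\SL_3(\cO_d)$, and the action is virtually a Kummer example, built on a torus isogenous to the cube of an elliptic curve.
\end{thm}

Here we replace $\Aut(M)$ by the group $\Bim(M)$ of bimeromorphic transformations. When $M$ is rational, this is the Cremona group in three variables. The proof of theorem \ref{thm:CZ} applies superrigidity to the action of $\Gamma$ on the cohomology ring of $M$, and $\Bim(M)$ has no such action. What remains is the {\bf first dynamical degree}
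$$
\lambda_1(f)=\lim_{n\to+\infty}\Big(\int_M (f^n)^*\kappa\wedge\kappa^2\Big)^{1/n},
$$
where $\kappa$ is a K\"ahler form. It is invariant under bimeromorphic conjugacy. For holomorphic actions of $\Gamma$, the hypothesis of theorem \ref{thm:CZ} means precisely that $\lambda_1(\gamma)>1$ for some $\gamma$ (see \cite[\S 2]{CZ1}).

\subsection{Examples: Compact and multiplicative tori}

\begin{eg}
The group $\SL_3(\Z)$ acts on the cube of every elliptic curve, and $\SL_3(\cO_d)$ acts on $(\C/\cO_d)^3$. A holomorphic action on $M$ is a {\bf Kummer example} if there is an equivariant bimeromorphic morphism from $M$ onto a finite quotient of a compact torus, on which the action is induced by automorphisms of the torus.
\end{eg}

\begin{eg}\label{eg:mono}
The group $\SL_3(\Z)$ acts by monomial transformations on $(\C^*)^3$ and on its quotient by $z\mapsto z^{-1}$. These actions have elements with $\lambda_1>1$. The monomial action is not conjugate to a holomorphic action on a projective threefold (see \cite[Remark 1.2]{Cor}).
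\end{eg}

\subsection{Main results}

Commensurability is understood in the adjoint group, up to an isomorphism.

\begin{thmA}
Let $\Gamma$ be a lattice in a connected, almost simple real Lie group of real rank at least $2$. Let $M$ be a connected compact K\"ahler threefold and $\rho:\Gamma\to\Bim(M)$ a morphism. One of the following holds.
\begin{enumerate}
\item $\lambda_1(\rho(\gamma))=1$ for every $\gamma$ in $\Gamma$.
\item $\Gamma$ is commensurable to $\SL_3(\Z)$ or $\SL_3(\cO_d)$, and $\rho$ is virtually bimeromorphically conjugate to a Kummer example.
\item $\Gamma$ is commensurable to $\SL_3(\Z)$, $M$ is projective, and $\rho$ is virtually birationally conjugate to an action by automorphisms on a quasi-affine threefold.
\end{enumerate}
\end{thmA}

Example \ref{eg:mono} shows that the third case is needed. Thus, passing from $\Aut(M)$ to $\Bim(M)$ creates new actions, but no new lattice.

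\begin{corB}
If $\Gamma$ is cocompact, or more generally is not commensurable to $\SL_3(\Z)$ or to some $\SL_3(\cO_d)$, then $\lambda_1=1$ on the image of every morphism from $\Gamma$ to $\Bim(M)$. This applies in particular to the Cremona group in three variables.
\end{corB}

Theorem A stops short of a complete classification in two respects. We do not prove that the degrees are bounded in case (1), nor that example \ref{eg:mono} exhausts case (3). Also, \cite{CZ1} allows irreducible lattices in semi-simple groups, whereas we assume that $G$ is simple.

\subsection{Organization of the paper}

The main case is that of a projective threefold. Assume that $\lambda_1(\gamma)>1$ for some $\gamma$.

\smallskip\noindent(1) By property (T), $\Gamma$ acts by automorphisms on a quasi-projective threefold $U$. Section \ref{sec:prelim} introduces divisor classes on its compactifications, and derives a contraction lemma from the Hodge index theorem.

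\smallskip\noindent(2) Section \ref{sec:geod} shows that degrees grow exponentially along a generic singular geodesic of $\Gamma\backslash G$. This produces limit classes of divisors $\eta$ and of curves $\zeta$, and forces the root system of $G$ to be $A_2$.

\smallskip\noindent(3) In section \ref{sec:mass}, $\zeta$ meets the boundary of $U$. It does so along finitely many valuations, and their value groups identify $\Gamma$ with $\SL_3(\Z)$.

\smallskip\noindent(4) In section \ref{sec:nomass}, $\zeta$ does not meet the boundary. The difficulty is that the classes $\eta$ might still have infinitely many base curves at infinity. We encode these curves in self-adjoint operators, constrain the operators by the topology of $U$, and show that they vanish. The boundary can then be contracted, and theorem \ref{thm:CZ} applies.

\smallskip\noindent(5) Section \ref{sec:kahler} treats non-projective threefolds.

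\subsection{Notes and references}

Birational actions of lattices on surfaces are classified by D\'eserti \cite{Des}, Cantat \cite{Can} and Zhao \cite{Zhao}. Cantat and Xie \cite{CX} bound the rank of $G$ by the dimension of the variety, assuming the congruence subgroup property. Theorem A concerns the next dimension, where elements with $\lambda_1>1$ appear, and makes no such assumption. Its starting point is the regularization theorem of Cornulier \cite{Cor} and Lonjou--Urech \cite{LU}. For smooth actions of lattices of $\SL_n(\R)$ on $n$-manifolds with positive entropy, Brown and Lee \cite{BL} also single out $\SL_n(\Z)$.

Several ideas are borrowed. Limit classes and limit valuations for a single transformation are constructed by Dang and Favre \cite{DF}. The averaging in \S\ref{par:pos} is adapted from Brown, Fisher and Hurtado \cite{BFH,BFH2}. Products of eigenclasses are used as in Dinh and Sibony \cite{DS}, and \S\ref{par:rank3} follows the method of Margulis and Zimmer \cite{Zim}.

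\section{Models, degrees, and the Hodge index theorem}\label{sec:prelim}

\subsection{A quasi-projective model}

Until section \ref{sec:kahler}, $M$ is projective and some element of $\Gamma$ has $\lambda_1>1$. We omit $\rho$ from the notation. Since $\Gamma$ has property (T), its action is birationally conjugate to an action by automorphisms on a smooth quasi-projective variety $U$, and its image is virtually torsion free (\cite[Theorem 1.1, Remark 1.2, Corollary 1.3]{Cor}). Passing to a finite index subgroup, we may therefore assume that $G$ is adjoint. The variety $U$ and the action are defined over a countable algebraically closed field $\bk\subset\C$, over which we work.

A {\bf compactification} of $U$ is a smooth projective variety $Y\supset U$ whose boundary $\partial_Y=Y\setminus U$ is a divisor with simple normal crossings, any two components meeting along at most one irreducible curve. Fix one of them, $X$, and write $\partial=\partial_X$.

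\subsection{Divisor classes}

Let $\cC$ be the inductive limit, under pull-back, of the real N\'eron--Severi spaces $N^1(Y)$ of all smooth projective birational models of $X$. We write $x\le y$ when $y-x$ is pseudo-effective. The group $\Gamma$ acts on $\cC$ by $\gamma_*=(\gamma^*)^{-1}$, preserving the nef cone and the intersection product. We use three classical facts (see \cite{Laz}).
\begin{itemize}
\item[(H)] If $b$ is nef, the form $(u,u')\mapsto u\cdot u'\cdot b$ has at most one positive eigenvalue. So, if $x^2\cdot b>0$, then
$n_b(u)^2=2(u\cdot x\cdot b)^2/(x^2\cdot b)-u^2\cdot b$ is non-negative, and $|u\cdot u'\cdot b|\le n_b(u)n_b(u')$.
\item[(S)] If $x,y$ are nef and $x^3>0$, then $y\le 3\,(y\cdot x^2/x^3)\,x$.
\item[(KT)] If $x,y$ are nef, then $(x^2\cdot y)^3\ge (x^3)^2\,y^3$.
\end{itemize}
Set $|y|_x=y\cdot x^2$. Fix a real multiple $H$ of an ample divisor on $X$, with $H^3=1$. Write $|y|=|y|_H$ and $\deg(\gamma)=|\gamma_*H|$. By (KT), $\deg(\gamma^{-1})\le\deg(\gamma)^2$.

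Let $\overline{\cC}$ be the completion of $\cC$ for the norm
$$
\|u\|=\sup\{\,|u\cdot b\cdot b'|\ ;\ b,b' \text{ nef},\ |b|=|b'|=1\,\},
$$
and let $\cN$ be the closure of the nef cone. The space $\overline\cC$ is separable. By (S), $|y|\le\|y\|\le9|y|$ on $\cN$, and each $\gamma_*$ is bounded. The intersection product extends continuously to $\overline\cC\times\cN\times\cN$, and (H) and (KT) hold on $\cN$. So does (S), once tested against a limit of products of two nef classes. We view such products as linear forms on $\overline\cC$.

Let $\Div$ be the inductive limit of the spaces $\Div(Y)$ of real divisors supported on the boundaries of the compactifications. Its elements are the {\bf divisors at infinity}; inequalities between them are meant coefficientwise. Let $\cC_U=N^1(X)+\Div\subset\cC$. This subspace is $\Gamma$-invariant, and its quotient $N^1(U)$ by $\Div$ has finite dimension. The push-forward $u\mapsto u_Y\in N^1(Y)$ is continuous, so the projection extends to an equivariant map
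$$
\pi:\overline{\cC_U}\to N^1(U),
$$
whose kernel is the closure of $\Div$.

\begin{lem}\label{lem:iso}
Let $\eta_1,\eta_2,\eta_3$ be non-zero elements of $\cN$ with $\eta_i^2=0$. If $\eta_1\eta_2=0$, then $\eta_1$ and $\eta_2$ are proportional. If $\eta_1\eta_2\eta_3=0$, then $\eta_1\eta_2$ and $\eta_1\eta_3$ are linearly dependent.
\end{lem}

\begin{proof}
For a form with exactly one positive eigenvalue, two orthogonal isotropic vectors are dependent modulo the radical. The form defined by $\eta_1$ gives the second assertion. For the first, and for each nef $b$, some $\eta_1-s_b\eta_2$ is in the radical of the form defined by $b+H$. Both $\eta_1-s_b\eta_2$ and $\eta_1-s_0\eta_2$ are orthogonal to $H\cdot(b+H)$. Hence $s_b=s_0$ and $\|\eta_1-s_0\eta_2\|=0$.
\end{proof}

\subsection{Contraction}

\begin{lem}\label{lem:contr}
There is an absolute constant $C$ such that, for all nef $x,x'\in\cC$ with $x^3=x'^3=1$ and all $y,y',h\in\cN$,
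$$
\Big|\,y\cdot y'\cdot\Big(h-\frac{|h|_x}{|x'|_x}\,x'\Big)\Big|\ \le\ C\,|y|_x\,|y'|_x\,|h|_{x'}\,|x|_{x'}^{1/2}.
$$
\end{lem}

\begin{proof}
We may assume that $y,y',h$ lie in $\cC$ and $|y|_x=|y'|_x=|h|_{x'}=1$. Then $y,y'\le3x$, $h\le 3x'$, and $s=|h|_x/|x'|_x\le3$. Put $u=h-sx'$ and $e^2=|x|_{x'}$. For $b=x$ or $b=x+y$,
$$
-u^2\cdot b\le 2s\,h\cdot x'\cdot b\le 72e^2 .
$$
Since $u\cdot x^2=0$, we get $n_x(u)=O(e)$, so $u\cdot x\cdot y$ and $u\cdot x\cdot y'$ are $O(e)$. It follows that $n_{x+y}(u)=O(e)$, and then that $u\cdot y'\cdot(x+y)=O(e)$.
\end{proof}

\begin{lem}\label{lem:conv}
Let $(x_n)$ be nef classes with $x_n^3=1$, such that $|x_{n+1}|_{x_n}=e^{o(n)}$, $x_n\cdot H^2=e^{n\lambda+o(n)}$ and $x_n^2\cdot H=e^{n\lambda'+o(n)}$.
\begin{enumerate}
\item If $2\lambda>\lambda'$, then $x_n/|x_n|$ converges to a class $\eta\in\cN$ with $\eta^2=0$.
\item If $2\lambda'>\lambda$, then $x_n^2/(x_n^2\cdot H)$ converges in the dual of $\overline\cC$.
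\end{enumerate}
The convergence is in norm and exponentially fast. The limits do not change if $x_n$ is replaced by a nef $y_n$ with $y_n^3=1$ and $|y_n|_{x_n}=e^{o(n)}$.
\end{lem}

\begin{proof}
For (1), apply lemma \ref{lem:contr} with $x=H$, $x'=x_n$ and $h=x_{n+1}$ or $y_n$. The normalized classes differ by at most $e^{n(\lambda'/2-\lambda)+o(n)}$, and $\eta^2\cdot H=\lim x_n^2\cdot H/|x_n|^2=0$. For (2), take $x=x_n$, $x'=H$, and $y=y'=x_{n+1}$ or $y_n$.
\end{proof}

\section{Degrees along geodesics}\label{sec:geod}

\subsection{Exponents}

Let $\Omega=\Gamma\backslash G$, with its Haar probability measure. Fix a left invariant Riemannian distance on $G$, and let $r(g)=\dist(g,\Gamma)$; this is an integrable function on $\Omega$. Choose $\gamma_g\in\Gamma$ nearest to $g$, measurably and equivariantly, and set
$$
H_g=(\gamma_g)_*H,\qquad |y|_g=|y|_{H_g},\qquad \ell(g,h)=\log(3|H_h|_g).
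$$
The function $\ell$ is positive and $\Gamma$-invariant, and satisfies the triangle inequality by (S). Since $\Gamma$ is undistorted in $G$ \cite{LMR},
\begin{equation}\label{eq:temp}
\ell(g,h)\le C\,(1+\dist(g,h)+r(g)+r(h)).
\end{equation}
Let $A=\exp\fa$ be a maximal split torus of $G$ and $W$ its Weyl group. If $a\in\fa$, and $\mu$ is a probability measure on $\Omega$ which is invariant under $e^{\R a}$ and integrates $r$, set
$$
\lambda_\mu(a)=\lim_{t\to+\infty}\frac1t\int \ell(g,ge^{ta})\,d\mu(g).
$$
This number is affine in $\mu$, and does not change when $\mu$ is translated by an element that centralizes $a$. If $\mu$ is $A$-invariant, $\lambda_\mu$ is convex and positively homogeneous on $\fa$. Smoothing $\ell$ by convolution in both variables, one writes $\lambda_\mu(a)$ as an infimum of integrals of continuous functions which are $O(1+r)$. So $\lambda_\mu(a)$ is upper semi-continuous on every family of measures for which $r$ is uniformly integrable. For the Haar measure we simply write $\lambda$.

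\subsection{Positivity}\label{par:pos}

\begin{lem}\label{lem:flat}
There is a compactly supported $A$-invariant probability measure $\mu_0$ on $\Omega$ with $\lambda_{\mu_0}\not\equiv0$.
\end{lem}

\begin{proof}
Choose $f\in\Gamma$ such that $\theta=\lim\deg(f^n)^{1/n}$ is larger than $1$ and at least $\lim\deg(f^{-n})^{1/n}$. By lemma \ref{lem:conv}, $f^n_*H/\deg(f^n)$ and $(f^{-n}_*H)^2/\deg(f^n)$ have limits $\eta$ and $\zeta$, and $f_*\eta=\theta\eta$. By lemma \ref{lem:contr}, with $x=f^{-n}_*H$ and $x'=H$,
\begin{equation}\label{eq:prox}
f^n_*h/\deg(f^n)\longrightarrow(\zeta\cdot h)\,\eta
\end{equation}
exponentially fast, uniformly for $h\in\cN$ with $|h|=1$. Since $\theta^n/\deg(f^n)$ does not decay exponentially, $\zeta\cdot\eta>0$.

Let $\Gamma'$ be the group generated by all $\delta\in\Gamma$ with $\zeta\cdot\delta_*\eta>0$. Its index is at most $3$. Otherwise, there would be translates $(\eta_i,\zeta_i)$ of $(\eta,\zeta)$, for $1\le i\le4$, such that $\zeta_i\cdot\eta_j$ vanishes exactly when $i\ne j$. Then $\eta_1\eta_2\ne0$ by lemma \ref{lem:iso}. Since $\zeta_4$ vanishes on $\eta_1+\eta_2+\eta_3$, (S) gives $\eta_1\eta_2\eta_3=0$. For $x=\eta_1+\eta_2+\eps H$, the ratio $\eta_3\cdot x^2/x^3$ is therefore bounded as $\eps\to0$. Then (S) gives $\zeta_3\cdot\eta_3=O(\eps)$, which is absurd.

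Choose a finite generating set $\Delta\ni1$ of $\Gamma'$ made of such elements $\delta$, and a small neighborhood of $\eta$ in $\cN$. By \eqref{eq:prox}, for $n\geq n_0$ and $\delta\in\Delta$, $f^n\delta$ preserves the cone over this neighborhood and multiplies $|\cdot|$ by at least $2$ on it. These elements generate a Zariski dense semigroup, on which $\lambda_1>1$.

By a theorem of Prasad and Rapinchuk \cite{PR}, every Zariski dense semigroup of $G$ contains a regular, $\R$-regular element $f'$ that generates a Zariski dense subgroup of its connected centralizer $T$. The quotient $(\Gamma\cap T)\backslash T$ is compact. This is clear if $\Gamma$ is cocompact. Otherwise $\Gamma$ is arithmetic for a $\Q$-structure on $G$, and $T$ is a $\Q$-torus without rational character. Choose $g$ with $gAg^{-1}\subset T$. The invariant probability measure $\mu_0$ on $\Gamma\backslash\Gamma Tg$ has a positive exponent in the direction of the split part of $g^{-1}f'g$.
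\end{proof}

\begin{pro}\label{pro:pos}
The function $\lambda$ is not identically zero.
\end{pro}

\begin{proof}
By convexity, $\lambda_{\mu_0}(a)>0$ for some $a$ on an edge of a Weyl chamber. Let $\beta_1$ be the simple root that does not vanish on $a$, and $N'$ the group generated by the positive root groups that centralize $a$. Average $\mu_0$ over F{\o}lner boxes of $N'$ and take a limit; then do the same with $A$. This gives an $AN'$-invariant measure $\mu_1$.

Let $w$ be the longest element in the stabilizer of $a$ in $W$. The roots $-\beta_1$ and $w\beta_1$ are not proportional, and their root groups commute with $N'$. If $\lambda_{\mu_1}\not\equiv 0$, then $\lambda_{\mu_1}(a')>0$ for some $a'$ in the kernel of one of these two roots, say $\beta$. Averaging $\mu_1$ along the root group $U_\beta$, then along $A$, gives a measure $\mu_2$ invariant under $A$, $N'$ and $U_\beta$.

All the measures in this construction are limits of averages of images of the Lebesgue measure of a cube by maps $s\mapsto y\,u(s)$. Here $y$ is in the support of $\mu_0$, and $u$ is polynomial of bounded degree with $u(0)=1$. By quantitative non-divergence \cite[\S 5]{KM}, they give mass at most $Ce^{-cR}$ to $\{r>R\}$, with uniform constants. So no mass is lost and semi-continuity applies: $\lambda_{\mu_1}(a)>0$, and then $\lambda_{\mu_2}(a')>0$.

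Finally, a probability measure on $\Omega$ which is invariant under $A$ and a root group is invariant under the opposite root group \cite[Proposition 2.1]{Ra1}. The stabilizer of $\mu_2$ thus contains all root groups that centralize $a$, hence a representative of $w$, hence $U_{\pm\beta_1}$. So $\mu_2$ is the Haar measure.
\end{proof}

\subsection{Limit classes}

From now on, $a$ lies on an edge of a Weyl chamber and
$$
\lambda(a)>0,\qquad \lambda(a)\ge\lambda(-a).
$$
Write $a_t=e^{ta}$. Let $L$ be the centralizer of $a$, and $Q^{\pm}$ the parabolic subgroup of all $q$ such that $a_{-t}qa_t$ stays bounded as $t\to\pm\infty$. By the theorems of Kingman and Moore, \eqref{eq:temp}, and lemma \ref{lem:conv}, the limits
$$
\eta(g)=\lim_{n\to+\infty}\frac{H_{ga_n}}{|H_{ga_n}|},\qquad
\zeta(g)=\lim_{n\to+\infty}\frac{H_{ga_{-n}}^2}{H_{ga_{-n}}^2\cdot H}
$$
exist almost everywhere. The class $\eta$ lies in $\cN\cap\overline{\cC_U}$, has square zero, and is right $Q^+$-invariant. The form $\zeta$ is right $Q^-$-invariant. Both are $\Gamma$-equivariant up to positive factors.

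\begin{pro}\label{pro:A2}
The restricted root system of $G$ is $A_2$. For almost every $g$, we have $\zeta(g)\cdot\eta(g)>0$ and
\begin{equation}\label{eq:drift}
\zeta(g)\cdot H_{ga_n}=e^{n\lambda(a)+o(n)} .
\end{equation}
For almost every pair $(g,g')$, the product $\eta(g)\eta(g')$ is a positive multiple of $\zeta(h)$, where $h$ can be chosen in any given conull set. The essential range of $\eta$ contains three classes with positive product.
\end{pro}

\begin{proof}
For $b\in\fa$, let $\chi(b)$ be the integral over $\Omega$ of $\log(|\eta(g)|_g/|\eta(g)|_{ge^b})$. This is a linear form, invariant under the Weyl group $W_L$ of $L$. For $b=a$, the integrand is the dominated limit of $\ell(g,ga_n)-\ell(ga_1,ga_n)$. Hence $\chi(a)=\lambda(a)>0$.

For $w$ in the normalizer of $A$, the class $\eta(gw)$ is right $A$-invariant, and $|\eta(gw)|_{ge^{nb}}=e^{-n(w\chi)(b)+o(n)}$. Let $\chi_1,\chi_2,\chi_3$ be distinct elements of $W\chi$, and $\eta_1,\eta_2,\eta_3$ the corresponding classes. They are almost surely pairwise non-proportional, so $\eta_i\eta_j\neq0$ for $i\ne j$. The ratio $\eta_i\eta_j\cdot H_g/(|\eta_i|_g|\eta_j|_g)$ is a positive function on $\Omega$. By recurrence, $\eta_i\eta_j\cdot H_{ge^{nb}}$ has growth rate $-(\chi_i+\chi_j)(b)$ along return times. Thus $\eta_1\eta_2$ and $\eta_1\eta_3$ are not proportional, and $\eta_1\eta_2\eta_3>0$ by lemma \ref{lem:iso}. Recurrence of $\eta_1\eta_2\eta_3/\prod|\eta_i|_g$ now gives
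$$
\chi_1+\chi_2+\chi_3=0 .
$$
The orbit $W\chi$ spans $\fa^*$ and has sum zero, so it has at least three elements. By this relation it has exactly three, and the root system is $A_2$.

Take $\chi_1=\chi$. As $W_L$ exchanges $\chi_2$ and $\chi_3$, both take the value $-\lambda(a)/2$ on $a$. Apply lemma \ref{lem:contr} with $x=H_{ga_{-n}}$, $x'=H$, $y=\eta_2$, $y'=\eta_3$. The right hand side is $e^{n(\lambda(-a)/2-\lambda(a))+o(n)}$, so $\zeta$ is proportional to $\eta_2\eta_3$. This gives $\zeta\cdot\eta>0$ and, with Birkhoff's theorem, \eqref{eq:drift}. The assertion on pairs follows because $G$ is transitive on pairs of distinct points of $G/Q^+$.
\end{proof}

For generic $g$, put $\gamma_n=\gamma_{ga_{-n}}$ and $d_n=|\gamma_n^*H|$. Lemma \ref{lem:contr}, with $x=(\gamma_n)_*H$ and $x'=H$, shows that for every $h$ in the span of $\cN$ and every nef $\omega$,
\begin{equation}\label{eq:rankone}
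\big\|\gamma_n^*h-(\zeta(g)\cdot h)\,\gamma_n^*H\big\|=o(d_n),
\end{equation}
\begin{equation}\label{eq:small}
((\gamma_n)_*\omega)^2\cdot h=o(d_n)\quad\text{if }\ \zeta(g)\cdot h=0 .
\end{equation}
Note also that $\gamma_n^*\eta(g)$ is proportional to $\eta(g_n)$, where $g_n=\gamma_n^{-1}ga_{-n}$ represents the orbit of $g$ in a fixed fundamental domain.

By ergodicity, either $\zeta\cdot\partial>0$ almost everywhere, or $\zeta$ vanishes on $\Div$ almost everywhere. The next two sections treat these cases.

\section{Limit curves that meet the boundary}\label{sec:mass}

\begin{thm}\label{thm:mass}
If $\zeta\cdot\partial>0$, then $\Gamma$ is commensurable to $\SL_3(\Z)$ and preserves a non-empty quasi-affine open subset of $U$.
\end{thm}

We begin with the last assertion. Applying \eqref{eq:rankone} to $h=\partial$ and $h=\eta(g)$, we get $\pi(\eta(g_n))\to0$. By recurrence, $\pi(\eta)=0$ almost everywhere. A sum of three such classes has a big push-forward to $X$, so $\partial$ is big. Hence there is a non-zero $f\in\cO(U)$ such that $\{f\neq0\}$ is affine. The union of all these affine sets is invariant and quasi-affine.

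\subsection{Valuations}

Let $D_1,\dots,D_m$ be the components of $\partial$. For $\varphi\in\Div$,
$$
(\gamma_*H)^2\cdot\varphi=\sum_{i=1}^m(H^2\cdot D_i)\,\mathrm{ord}_{D_i}(\gamma^*\varphi).
$$
The Berkovich space of $X$ over the trivially valued field $\bk$ is compact. So the restriction of $\zeta(g)$ to $\Div$ is a sum of at most $m$ semi-valuations $v$ with $0<v(\partial)<\infty$. Here a semi-valuation is a real valuation on the function field of a subvariety. Such a $v$ is determined by its values on $\Div$, and commutes with the minimum of two rational divisors. Pairwise non-proportional ones are therefore linearly independent, and the decomposition of $\zeta(g)$ is unique.

The pairs $(g,\R_+v)$, taken modulo $\Gamma$, form a finite extension of $\Omega$ on which $Q^-$ acts. Let $\hat\Omega$ be an ergodic component for the identity component of $Q^-$. Let $N$ be the unipotent radical of $Q^-$, let $S$ be generated by the root groups in $L$, and let $P=S\ltimes N$. Since the root system is $A_2$, $N$ is a vector group on which the non-compact simple group $S$ acts irreducibly and non-trivially. So $(P,N)$ has the relative property (T) \cite[\S 1.4]{BHV}.

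By Moore's theorem, every unbounded subgroup has finitely many ergodic components in $\hat\Omega$. Those of $N$ are permuted by a connected group, so $N$ is ergodic. By Mautner's lemma, $(a_t)$ is ergodic too.

For $y\in\hat\Omega$, let $\Lambda_y$ be the value group of $v$, viewed as an abstract group. These groups form an equivariant bundle. Their rational rank $k$ is constant, and $k\le3$ by Abhyankar's inequality. If $k=3$, then $v$ is a valuation of $\bk(X)$ with residue field $\bk$, and $\Lambda_y\simeq\Z^3$.

\subsection{Small rational rank}

Call a cocycle $c$ {\bf tight on $N$} if the laws of $c(n,\cdot)$, $n\in N$, form a tight family. This is invariant under measurable conjugacy. A cocycle of $P$ into a group with a proper conditionally negative definite function $\psi$ is tight on $N$. Indeed, the positive definite functions $q\mapsto\int e^{-s\psi(c(q,y))}dy$ tend to $1$ locally uniformly as $s\to0$, hence uniformly on $N$ \cite{Jol}. This applies to $\R$, to $\GL_1(\R)\times\GL_2(\R)$, and to the discrete group $\GL_2(\Q)$ \cite{GHW}.

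If $c$ is tight on $N$, the skew product has a non-zero $N$-invariant $L^2$ function, which gives an $N$-equivariant family of probability measures on the target. For a discrete target we get an equivariant family of finite sets. For the target $\R$, the median shows that $c$ is a coboundary on $N$.

\begin{lem}\label{lem:tight}
The cocycle with values in $\GL_k(\Q)$ defined by the bundle $\Lambda_y\otimes\Q$ is not tight on $N$. In particular, $k=3$.
\end{lem}

\begin{proof}
The rescaling of $v$ defines a real cocycle, so we can normalize $v$ measurably in an $N$-invariant way. Suppose that the cocycle is tight. Then there is an $N$-equivariant finite set of bases of $\Lambda_y\otimes\Q$. Its image under $v$ is a finite subset of $\R^k$, which is constant by ergodicity. So the $\Q$-span $\Lambda\subset\R$ of the values of $v$ does not depend on $y$. Since $a_t$ normalizes $N$, the factor by which it rescales $v$ is $N$-invariant, hence of the form $e^{ct}$. By \eqref{eq:drift} and recurrence, $c\ne0$. But the countable set $\Lambda$ cannot be invariant under all $e^{ct}$.
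\end{proof}

\subsection{Rational rank three}\label{par:rank3}

Set $E_y=\Lambda_y\otimes\R$. Given an ample divisor $B$, consider the closed convex hull in $E_y$ of the vectors $v(s/s')/j$, where $s,s'$ are non-zero sections of $jB$ and $j\geq 1$. It is symmetric and has non-empty interior. It is bounded, because the sections of $jB$ take only $O(j^3)$ values \cite[\S 1]{KK}. By (S), two divisors give norms whose ratio is bounded by a constant times their mutual degrees. We use the norm attached to $H_g$. By \eqref{eq:temp}, the linear cocycle on $E$ is then log-integrable.

The Lyapunov exponents of $a_t$ on $E$ have sum zero, because the lattices $\Lambda_y$ are preserved. They are not all zero, because the covector $v$ has a non-zero exponent by \eqref{eq:drift}. Let $p$ be the projection onto the sum of the Oseledets spaces with positive exponent, along the other ones. It is an $AS$-invariant section of $\End(E)$, of rank $1$ or $2$. It is not $N$-invariant. Otherwise the cocycle of $P$ would be conjugate into $\GL_1(\R)\times\GL_2(\R)$, so the $\GL_3(\Z)$-valued cocycle would be tight on $N$, against lemma \ref{lem:tight}.

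\begin{lem}\label{lem:std}
There is an isomorphism $G\simeq\PGL_3(\R)$, and a measurable trivialization of $E$ up to scalars, in which the cocycle of $P$ is the inclusion $P\subset\PGL_3(\R)$.
\end{lem}

\begin{proof}
Let $\mathcal W$ be a finite dimensional $A$-invariant space of measurable sections of $\End(E)$, and $U_\beta$ a root group in $P$. Pick $b\ne1$ in $\exp(\ker\beta)$. Some non-zero polynomial in $b$ kills $\mathcal W$, hence also $U_\beta\mathcal W$. Its kernel has finite dimension, because $b$ has finitely many ergodic components. So $U_\beta\mathcal W$ again spans a finite dimensional $A$-invariant space. Since $P$ is a finite product of root groups, the orbit $Pp$ spans a finite dimensional space.

Let $\mathcal A$ be the unital algebra generated by $Pp$. It is an increasing union of finite dimensional $P$-modules. On each of them, the kernel of the evaluation at $y$ has a $P$-invariant law in a Grassmannian. The group $P$ is generated by elements that act unipotently, so this law is carried by fixed points. By ergodicity the kernel is constant, hence zero. Thus $\mathcal A$ embeds in $\End(E_y)$ for almost every $y$.

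Differentiating the orbit of $p$ gives a non-zero $S$-equivariant map
$$
\fn\longrightarrow p\mathcal A(1-p)\oplus(1-p)\mathcal Ap .
$$
Each summand has dimension at most $2$, and $\fn$ is irreducible of dimension at least $2$. So $\dim\fn=2$, $G\simeq\PGL_3(\R)$, and one of the summands has dimension $2$.

Let $e\in\{p,1-p\}$ have rank one. Then $\mathcal Ae\simeq E_y$ or $e\mathcal A\simeq E_y^*$ as $\mathcal A$-modules, and the commutant of $\mathcal A$ in $\End(E_y)$ consists of scalars. Hence $E_y$ is identified with a fixed module, uniquely up to a scalar. In this trivialization, the action of $q\in P$ is determined up to a scalar by its action on $\mathcal A$, so it does not depend on $y$. We obtain a morphism from $P\simeq\SL_2(\R)\ltimes\R^2$ to $\PGL_3(\R)$ which is non-trivial on $\R^2$. Such a morphism is the standard embedding up to an automorphism of $\PGL_3(\R)$.
\end{proof}

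\begin{proof}[End of the proof of theorem \ref{thm:mass}]
By lemma \ref{lem:std}, $y\mapsto\Lambda_y$ is a $P$-equivariant map from $\hat\Omega$ to $\PGL_3(\Z)\backslash G$. It gives an ergodic $P$-invariant probability measure on $\Omega\times\PGL_3(\Z)\backslash G$, which projects to the Haar measure of $\Omega$ with finite fibers. As $P$ is generated by unipotent subgroups, Ratner's theorem \cite{Ra2} says that this measure is homogeneous under a closed connected subgroup of $G\times G$. This subgroup maps onto the first factor with discrete kernel and contains the diagonal copy of $P$. It is therefore the graph of an automorphism. It has an orbit of finite volume, so $\Gamma$ is commensurable to $\SL_3(\Z)$.
\end{proof}

\section{Limit curves that avoid the boundary}\label{sec:nomass}

\begin{thm}\label{thm:nomass}
If $\zeta$ vanishes on $\Div$, the action of $\Gamma$ is birationally conjugate to an action by automorphisms on a smooth projective threefold.
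\end{thm}

Together with theorems \ref{thm:CZ} and \ref{thm:mass}, this proves theorem A for projective $M$.

\subsection{A linear family of nef classes}

Let $\cH\subset\cN$ be the essential range of $\eta$. Let $V$ be its linear span and $V_+$ the convex cone it generates; both are $\Gamma$-invariant. By proposition \ref{pro:A2} and continuity,
\begin{equation}\label{eq:orth}
v\cdot w\cdot\varphi=0\qquad\text{for all } v,w\in V,\ \varphi\in\Div .
\end{equation}
Fix $\alpha=v_1+\dots+v_m$, with $v_i\in\cH$, such that $\alpha^3>0$ and the $\pi(v_i)$ span $\pi(V)$. There is a constant $C$ such that
\begin{equation}\label{eq:unit}
C\|\pi(w)\|\,\alpha\pm w\ \in\ V_++(V\cap\ker\pi)\qquad\text{for all } w\in V .
\end{equation}
By (KT) and Fujita approximation, every big $D\in\cC$ satisfies
\begin{equation}\label{eq:vol}
\vol(D)\le(\alpha^2\cdot D)^3/(\alpha^3)^2 .
\end{equation}
Equality holds for $D=\alpha_X$. Indeed, $\alpha^2\cdot\alpha_X=\alpha^3$ by \eqref{eq:orth}, and $\vol(\alpha_X)\geq\alpha^3$ because push-forward does not decrease the volume.

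\begin{lem}\label{lem:shrink}
After replacing $U$ by an invariant dense open subset and changing $X$, we may assume that \eqref{eq:orth} holds and that $\pi(\alpha)=\pi(\omega)$ for an ample class $\omega\in N^1(X)$.
\end{lem}

\begin{proof}
Let $Z$ be the intersection of $U$ with the augmented base locus $B_+(\alpha_X+t\partial)$, for $t$ large. A point of $U$ is outside $Z$ if and only if $\pi(\alpha)=\pi(B+F)$, with $B$ ample on some compactification and $F$ effective and not passing through this point. By \eqref{eq:unit}, $Z$ does not depend on the choice of $\alpha$. It is therefore $\Gamma$-invariant.

Let $E$ be a prime divisor on some model, which lies above $Z$ or is exceptional over $X$. Then $E$ is in the augmented base locus of the pull-back of $\alpha_X$, so $\vol(\alpha_X+sE)$ is constant for $s\ge0$ \cite{FKL}. The volume is differentiable on the big cone \cite{BFJ}, and \eqref{eq:vol} is an equality at $s=0$. Hence $\alpha^2\cdot E=0$. This also holds for $\alpha+\eta+\eta'$, with $\eta,\eta'\in\cH$, so \eqref{eq:orth} holds for $U\setminus Z$. Finally, after blowing up above $Z\cup\partial$, the class $\alpha_X+t\partial$ is the sum of an ample class and a divisor supported above $Z\cup\partial$.
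\end{proof}

\begin{lem}\label{lem:fujita}\
\begin{enumerate}
\item Let $D=B+F$, with $B$ ample on a compactification and $F\geq0$ at infinity, and let $\eps>0$. Then $D=b+R$, with $b$ nef, $R$ at infinity, $0\le R\le F$, $b^3>\vol(D)-\eps$ and $b^2\cdot R<\eps$.
\item If nef classes $b_n$ satisfy $b_n^3\to\alpha^3$ and $\alpha^2\cdot b_n\to\alpha^3$, then $b_n\to\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take rational approximations $B_1$ and $F_1$, with $B-B_1$ ample and $0\le F_1\le F$. For $j$ large and divisible, the fixed part $R_j$ of $|j(B_1+F_1)|$ on a resolution is at most $jF_1$. Put $R=F-F_1+R_j/j$. The volume estimate is Fujita's theorem. The last estimate is the orthogonality inequality $(b^2\cdot R)^2\le C_D(\vol(D)-b^3)$ of \cite[Theorem 4.1]{BDPP}.

(2) By the Diskant inequality \cite[Theorem F]{BFJ}, if $x,y$ are nef and $x^3$, $y^3$, $x^2\cdot y$ are close enough to $\alpha^3$, then $(1-\eps)y\le x$. It follows that $x\cdot y^2$ is also close to $\alpha^3$, and $(1-\eps)x\le y$. Apply this to $y=b_n$ and to nef classes $x\in\cC$ tending to $\alpha$.
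\end{proof}

Choose $F\ge\partial$ at infinity on $X$ with $\alpha_X\le\omega+F$. Then $\vol(\omega+F)=\alpha^3$ by \eqref{eq:vol}. Lemma \ref{lem:fujita}, with $B=\omega+c\partial$ for a small $c>0$, gives nef classes
\begin{equation}\label{eq:approx}
\alpha_j=\omega+F_j\longrightarrow\alpha,\qquad c\partial\le F_j\le F .
\end{equation}

\subsection{A Hilbert space at infinity}

By (H) and \eqref{eq:orth}, the form $-w\cdot\varphi^2$ is non-negative on $\Div$ for every $w\in V_+$. Let $\cK$ be the Hilbert space obtained from $\Div$ and
$$
\langle\varphi,\psi\rangle=-\alpha\cdot\varphi\cdot\psi ,
$$
and let $\|\cdot\|_2$ be its norm. Our goal is to prove that $\cK=0$.

Let $\cL=\{b\in\cC_U\,;\ \pi(b)\in\pi(V)\}$ and $\cL(Y)=\cL\cap N^1(Y)$. For every compactification $Y$ dominating $X$, $\cL(Y)$ contains $\Div(Y)$ and is spanned by ample classes.

If $w\in V\cap\ker\pi$ and $b\in\cL(Y)$ is ample, \eqref{eq:orth} gives $w^2\cdot b=w\cdot\alpha\cdot b=0$, so $w\cdot b=0$ by (H). In particular $w\cdot\varphi\cdot\psi=0$ on $\Div$. With \eqref{eq:unit}, this shows that each $w\in V$ defines a bounded self-adjoint operator $T_w$ on $\cK$, by $\langle T_w\varphi,\psi\rangle=-w\cdot\varphi\cdot\psi$. It depends only on $\pi(w)$, it is non-negative for $w\in V_+$, and $T_\alpha=1$.

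Every $b\in\cL$ is the sum of an element of $V$ and a limit of divisors at infinity. These divisors can be chosen to be differences of bounded nef classes, so they converge in $\cK$ to a vector $\hat b$. By \eqref{eq:orth},
\begin{equation}\label{eq:hat}
\langle T_w\varphi,\hat b\rangle=-w\cdot\varphi\cdot b\qquad (w\in V,\ \varphi\in\Div,\ b\in\cL).
\end{equation}
The group $\Gamma$ acts on $\cK$ by bounded operators, the map $b\mapsto\hat b$ is equivariant, and $\langle T_wu,u'\rangle$ is invariant under the simultaneous action on $w$, $u$, $u'$.

Let $\cP\subset\cK$ be the closure of the cone of effective divisors, and let $\cS$ be the convex cone of all $\hat b$ with $b\in\cL$ nef. Then $\langle\cP,\cS\rangle\le0$. By \eqref{eq:approx}, $\hat\alpha_j\to0$ and $-\hat\omega-c\partial\in\cP$.

\begin{lem}\label{lem:step}
Let $\chi_0\in\cS$, $u\in\Div$ and $\eps>0$. There is $\chi\in\cS$ such that $\chi_0+u-\chi$ is within $\eps$ of $\cP$ and
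$$
\|\chi\|_2^2\le\|\chi_0+u\|_2^2+\tfrac12\|u\|_2^2+\eps .
$$
\end{lem}

\begin{proof}
Write $\chi_0=\hat b_0$ with $b_0$ nef. For $t$ large, choose $j$ such that $t^2\|\alpha-\alpha_j\|$ and $t\|\hat\alpha_j\|_2$ are at most $1/t$. Since $tF_j+u\ge\partial$, lemma \ref{lem:fujita} applies to $D=t\alpha_j+b_0+u$. It gives $D=b+R$ with $b^3>\vol(D)-1$ and $b^2\cdot R<1$. We have $D\ge(t-O(1))\alpha_j$ and $\alpha^2\cdot D=t\alpha^3+O(1)$. So $b/t\to\alpha$ as $t\to\infty$, and $b^2\cdot u=o(t^2)$.

Multiply $t\alpha_j=b+R-b_0-u$ by $b\cdot R$, and use $b_0\cdot b\cdot R\ge0$:
$$
t\,\alpha_j\cdot b\cdot R\ \le\ b^2\cdot R+b\cdot(R-u/2)^2-b\cdot u^2/4 .
$$
By (H), the middle term is at most $(b^2\cdot(R-u/2))^2/b^3=o(t)$. Since $R=D-b$ is a difference of nef classes of size $O(t)$, we may replace $\alpha_j$ by $\alpha$ on the left. Thus
$$
-\langle R,\hat b\rangle=\alpha\cdot b\cdot R\le\tfrac14\|u\|_2^2+o(1).
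$$
As $\hat b+R=\chi_0+u+o(1)$ in $\cK$, the vector $\chi=\hat b$ works for large $t$.
\end{proof}

\begin{pro}\label{pro:order}
For every $w\in V_+$, the operator $T_w$ preserves $\cP$.
\end{pro}

\begin{proof}
Let $u\in\Div$. Apply lemma \ref{lem:step} $n$ times to $u/n$, starting from $\chi_0=0$. By induction, the $i$-th vector has norm at most $(i+2\sqrt i)\|u\|_2/n$, up to an arbitrarily small error. So, for every $\eps>0$, there is $\chi\in\cS$ with $\|\chi\|_2\le\|u\|_2+\eps$ and $\|u-\chi-\varphi\|_2\leq\eps$ for some $\varphi\in\cP$. By density, this holds for all $u\in\cK$.

If $\langle u,\cP\rangle\le0$, then $\|u-\varphi\|_2^2\ge\|u\|_2^2+\|\varphi\|_2^2$. So $\varphi$ is small, and $u\in\overline\cS$. Hence $\overline\cS$ is the polar cone of $\cP$, and $\cP$ is the polar cone of $\cS$. The proposition now follows from \eqref{eq:hat}.
\end{proof}

\subsection{A topological constraint}

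Fix $v\in\{v_1,\dots,v_m\}$ and put $T=T_v$. Both $T$ and $1-T=T_{\alpha-v}$ are non-negative and preserve $\cP$. Call the polynomials $s^i(1-s)^j$ {\bf basic}; they span $\R[s]$. If $q$ is basic, then $q(T)$ and $1-q(T)$ preserve $\cP$. For $q\in\R[s]$, set
$$
\beta_q(\varphi,b)=-\langle q(T)\varphi,\hat b\rangle\qquad(\varphi\in\Div,\ b\in\cL).
$$
This form is symmetric on $\Div$. For $\varphi$ effective and $b$ nef,
\begin{equation}\label{eq:dom}
|\beta_q(\varphi,b)|\le C_q\;\alpha\cdot\varphi\cdot b .
\end{equation}

\begin{lem}\label{lem:local}
Let $E$ be a component of $\partial_Y$. If $b\in\cL(Y)$ is numerically trivial on $E$, then $\beta_q(E,b)=0$.
\end{lem}

\begin{proof}
On a suitable compactification, a rational divisor $\varphi$ at infinity is a difference $\varphi_+-\varphi_-$ of effective divisors with disjoint supports. Hence $\|\varphi_+\|_2\le\|\varphi\|_2$.

We may assume that $q$ is basic. Choose effective rational divisors $\varphi_n\to q(T)E$ and $\psi_n\to E-q(T)E$. Then
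$$
0\le(\varphi_n-E)_+\le(\varphi_n+\psi_n-E)_+,
$$
and the right hand side tends to $0$ in $\cK$. So $\alpha\cdot(\varphi_n-E)_+\cdot b'\to0$ for every nef $b'\in\cL$, and then for $b'=b$. Therefore $\beta_q(E,b)$ is the limit of $\alpha\cdot\min(\varphi_n,E)\cdot b$. This number is zero, because every component of $\min(\varphi_n,E)$ maps into $E$.
\end{proof}

\begin{lem}\label{lem:neg}
Let $\Delta\in\Div(Y)$ be exceptional over $X$, and let $b\in\cL(Y)$ be ample. Assume that $\Delta\cdot E\cdot\omega\ge0$ for all exceptional prime divisors $E$, and $\Delta\cdot E\cdot b\ge0$ for those mapped to points of $X$. Then $\Delta\le0$.
\end{lem}

\begin{proof}
This is the usual negativity lemma. If $\Delta'$ is the positive part of $\Delta$ on $Y$, then $\Delta'^2\cdot\omega\ge0$ and $\Delta'\cdot\omega^2=0$. By (H), $\Delta'\cdot\omega\cdot b=0$, so all components of $\Delta'$ are mapped to points. Then $\Delta'^2\cdot b\ge0$, and (H) gives $\Delta'\cdot b^2=0$.
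\end{proof}

\begin{pro}\label{pro:codim}
There is a subspace $I\subset\R[s]$ of finite codimension such that, for $q\in I$ and all nef $b\in\cL$,
$$
|\langle q(T)\hat b,\hat b\rangle|\le C'_q\ \partial\cdot b^2 .
$$
\end{pro}

\begin{proof}
Let $Y$ be a compactification dominating $X$, with boundary components $E_i$. We claim that $\sum_i\beta_q(E_i,b_i)$, for $b_i\in\cL(Y)$, depends only on the class of $\sum E_i\cdot b_i$ in $H_2(\partial_Y(\C),\R)$. If this class is zero, the Mayer--Vietoris spectral sequence gives numbers $c_{ij}=-c_{ji}$ such that $b_i-\sum_jc_{ij}E_j$ is homologically trivial on $E_i$. By lemma \ref{lem:local}, the sum equals $\sum c_{ij}\beta_q(E_i,E_j)$, which vanishes by symmetry.

So $\beta_q$ is represented on $Y$ by a class in $H^2(\partial_Y,\R)$, which can be chosen linear in $q$. The cokernel of $H^2(Y)\to H^2(\partial_Y)$ embeds in $H^3_c(U)$, and the quotient of $H^2(Y)$ by $\Div(Y)$ embeds in $H^2(U)$. Hence the divisors that are exceptional over $X$ span a subspace of $H^2(\partial_Y)$ whose codimension is bounded independently of $Y$.

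Let $I_Y$ be the space of all $q$ for which there is $\psi\in\Div(Y)$, exceptional over $X$, with
$$
\beta_q(\varphi,b)=\psi\cdot\varphi\cdot b\qquad\text{for all } \varphi\in\Div(Y),\ b\in\cL(Y).
$$
These spaces have bounded codimension, and they decrease as $Y$ increases, since $\psi$ can be pushed forward. So their intersection has finite codimension. Let $I$ consist of those $q$ in this intersection for which $\langle q(T)\hat b,\hat b\rangle$ vanishes on the finite dimensional space $\cL(X)$.

Let us bound $\psi$. By \eqref{eq:approx}, $\alpha_Y=\omega+F_Y$ with $c\partial\le F_Y\le F$. Let $F_X$ be the push-forward of $F_Y$ to $X$. By \eqref{eq:dom}, the divisors $\pm\psi-C_q(F_X-F_Y)$ satisfy the hypotheses of lemma \ref{lem:neg}, because the curves considered there are contracted in $X$. Hence $\pm\psi\le C_qF\le C'_q\partial$, with a constant independent of $Y$.

Finally, let $q\in I$, let $b\in\cL(Y)$ be nef, and let $b_X$ be its push-forward. Since $\psi\cdot b_X^2=0$,
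$$
\psi\cdot b^2=\beta_q(b-b_X,\,b+b_X)=-\langle q(T)\hat b,\hat b\rangle .
$$
The proposition follows.
\end{proof}

\subsection{Vanishing}

\begin{pro}\label{pro:zero}
The space $\cK$ is zero.
\end{pro}

\begin{proof}
Suppose not. Then $T_\eta\neq0$ for some $\eta\in\cH$. By continuity and ergodicity, $T_{\eta(g)}\ne0$ for almost every $g$. Moreover $\langle T_{\eta(g)}\hat\omega,\hat\omega\rangle>0$. Indeed, $T_{\eta(g)}$ preserves $\cP$, this cone contains no line, and $-\hat\omega-c\partial\in\cP$. So $T_{\eta(g)}\hat\omega=0$ would force $T_{\eta(g)}$ to vanish on all effective divisors.

Fix a generic $g$, write $\eta=\eta(g)$ and $\zeta=\zeta(g)$, and put $b_n=(\gamma_n)_*\omega$. Let $\nu_n$ be the measure on $[0,1]$ defined by
$$
\int q\,d\nu_n=\langle q(T)\hat b_n,\hat b_n\rangle/d_n .
$$
Its mass is $\langle T_{\gamma_n^*\alpha}\hat\omega,\hat\omega\rangle/d_n$, which is bounded. By \eqref{eq:unit} and $\zeta\cdot\eta>0$, this mass is at least a constant times $\langle T_{\eta(g_n)}\hat\omega,\hat\omega\rangle$. By recurrence, a subsequence of $(\nu_n)$ converges to a measure $\nu\ne0$.

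Let $q$ be basic. Since $-\hat b_n\in\cP$ and $\hat b_n\in\cS$, proposition \ref{pro:order} gives
\begin{equation}\label{eq:squeeze}
0\le\langle T_w\,q(T)\hat b_n,\hat b_n\rangle\le\langle T_w\hat b_n,\hat b_n\rangle\qquad(w\in V_+).
\end{equation}
For $w=(\gamma_n)_*\alpha$, the right hand side is $\|\hat\omega\|_2^2$. Now put $s(g)=(\zeta\cdot v)/(\zeta\cdot\alpha)$ and $w=v-s(g)\alpha$. By \eqref{eq:rankone}, $\pi(\gamma_n^*w)=o(d_n)$. By \eqref{eq:unit}, $o(d_n)(\gamma_n)_*\alpha\pm w$ lies in $V_+$ modulo $\ker\pi$. So \eqref{eq:squeeze} yields
$$
\int (s-s(g))\,q(s)\,d\nu(s)=0 .
$$
This holds for every basic $q$, hence $\nu$ is a point mass at $s(g)$.

On the other hand, $\partial\cdot b_n^2=o(d_n)$ by \eqref{eq:small}. By proposition \ref{pro:codim}, $\nu$ vanishes on $I$. So $s(g)$ is a common zero of $I$, and takes only finitely many values.

Let $v$ run over $v_1,\dots,v_m$. We see that the restriction of $\zeta(g)$ to $V$ lies almost surely on finitely many rays, which are permuted by $\Gamma$. Finite index subgroups of $\Gamma$ have no non-trivial positive character, so $\gamma\mapsto\zeta(g)\cdot\gamma_*\alpha$ is bounded. By (S), so is $\gamma\mapsto\zeta(g)\cdot\gamma_*H$. This contradicts \eqref{eq:drift}.
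\end{proof}

\subsection{Contraction of the boundary}

\begin{proof}[Proof of theorem \ref{thm:nomass}]
By proposition \ref{pro:zero}, $\alpha_Y\cdot E\cdot b=0$ for every component $E$ of $\partial_Y$ and every $b\in\cL(Y)$. Lemma \ref{lem:neg}, applied to $\pm(F_X-F_Y)$, gives $\alpha_Y=\alpha_X$. Every curve in $\partial$ is the image of some $E$, and $\alpha_X\cdot E\cdot\omega=0$. So $\alpha_X=\omega+F_X$ is numerically trivial on $\partial$.

This is a rational linear condition. We can therefore find a rational class $B$ on $X$, numerically trivial on $\partial$, and an effective rational divisor $F'$ with support $\partial$, such that $B-F'$ is ample. In particular $-F'$ is ample on $\partial$. By Grauert's criterion, $X(\C)$ contracts onto a normal compact space $X_0$, the union of $U$ and a finite set. Automorphisms of $U$ are proper, so they extend to $X_0$ continuously, and then holomorphically.

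Let $M'\to X_0$ be the functorial resolution of singularities. The group $\Gamma$ acts holomorphically on the Moishezon manifold $M'$. There is an effective exceptional divisor $F''$ on $M'$ such that $-F''$ is relatively ample. By the negativity lemma, $B$ is the pull-back of a class on $M'$. On a compactification dominating $X$ and $M'$, write
$$
tB-F''=t(B-F')+(tF'-F'').
$$
For $t$ large, the last term is effective and at infinity. So $tB-F''$ is nef, and is big on every subvariety that meets $U$. On subvarieties of $M'\setminus U$ it is numerically $-F''$, which is ample. By the Nakai--Moishezon criterion, $M'$ is projective.
\end{proof}

\section{Non-projective threefolds}\label{sec:kahler}

It remains to show that case (1) of theorem A holds when $M$ is not projective. The algebraic dimension of $M$ is then at most $2$.

Suppose first that $\Gamma$ preserves a meromorphic fibration onto a curve or a surface. A Kazhdan group acts on a curve through a finite group. On a compact K\"ahler surface, its bimeromorphic actions are finite or conjugate into $\PGL_3(\C)$ \cite{Can}. So, for a finite index subgroup, the dynamical degrees on the base and along the fibers are all equal to $1$. The product formula of \cite{DNT} gives $\lambda_1=1$ on $\Gamma$.

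This applies to the algebraic reduction when the algebraic dimension is $1$ or $2$. It also applies to the rational quotient when $M$ is uniruled of algebraic dimension $0$.

In the remaining case, $M$ is bimeromorphic to a finite quotient $T/F$ of a compact torus of algebraic dimension $0$ \cite{Fuj,CHP}. We may assume that $F$ contains no translation. Since $T$ contains no divisor, $F$ acts freely in codimension $1$, and the bimeromorphic transformations of $T/F$ are isomorphisms in codimension $1$. They act on the fundamental group of the smooth locus, a crystallographic group, and preserve its translation subgroup. Hence they lift to automorphisms of $T$. The group of all lifts of $\rho(\Gamma)$ is an extension by $F$, and $F$ acts faithfully on $H_1(T,\Z)$. A congruence subgroup therefore meets $F$ trivially, and a finite index subgroup of $\Gamma$ acts on $T$. As $T$ is not projective, theorem \ref{thm:CZ} shows that this subgroup acts virtually by translations. So $\lambda_1=1$ on $\Gamma$, and the proof of theorem A is complete.

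\end{document}
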